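\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{\textbf{Solving the profinite isomorphism problem for hyperbolic graphs of free groups with cyclic edge groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma,\Gamma'$ be fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups, with $\Gamma$ hyperbolic. By studying mod 2 cycles in finite covers, we prove that if $\Gamma,\Gamma'$ have the same finite quotients, then $\Gamma\cong\Gamma'$. Finite quotients turn out to distinguish all of Baumslag's parafree groups $G_{m,n}$ and $H_{m,n}$, whose isomorphism problems were solved by Chen. We also deduce that two elements of a free group which induce the same measure on every finite group differ by an automorphism.
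\end{abstract}

\section{Introduction}

With $[x,y]=x^{-1}y^{-1}xy$, consider Baumslag's groups
\begin{align*}
G_{m,n}&=\langle x,y,z\mid x=[z^m,x][z^n,y]\rangle, \qquad m\ne0,\ n>0,\\
H_{m,n}&=\langle x,y,z\mid x=[x^m,z^n][y,z]\rangle, \qquad m,n>0.
\end{align*}
They are parafree, with the same nilpotent quotients as the free group of rank two. Using cohomology jump loci in ${\rm GL}(2,\mathbb{C})$-character varieties, Chen \cite{Ch20} showed that within either family, distinct pairs $(m,n)$ give non-isomorphic groups. Earlier, finitely many cases had been settled by counting homomorphisms to finite groups \cite{LL94,BCH04}. One may ask whether finite quotients always suffice, and whether the special form of the relators matters.

Both families lie in the class $\mathcal{C}$ of fundamental groups of finite graphs of finitely generated free groups with cyclic (possibly trivial) edge groups. Wilton \cite{Wi18,Wi21} proved that free groups and surface groups are determined by their finite quotients among hyperbolic members of $\mathcal{C}$; see Morales \cite{Mo24} for the removal of hyperbolicity. Ascari and Fruchter \cite{AF25} extended Wilton's result to free products of free and surface groups. Recently, Jaikin-Zapirain, Souza and Zalesski \cite{JSZ26} showed that finite quotients detect whether a subgroup separable member of $\mathcal{C}$ is a free product.

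We settle the question for all hyperbolic members of $\mathcal{C}$.

\begin{thm}\label{thm:main}
Let $\Gamma,\Gamma'\in\mathcal{C}$, with $\Gamma$ hyperbolic. If $\Gamma$ and $\Gamma'$ have the same finite quotients, then $\Gamma\cong\Gamma'$.
\end{thm}

A member of $\mathcal{C}$ is hyperbolic if and only if it has no Baumslag--Solitar subgroup \cite{BF92}. Two-generator subgroups of parafree groups are free \cite{Ba69}, so the theorem covers every parafree group in $\mathcal{C}$. The hypothesis on $\Gamma$ cannot be omitted (Remark \ref{rmk:sharp}). For the two families, we obtain the following strengthening of \cite[Theorems 1.1 and 1.2]{Ch20}, by an independent proof.

\begin{thm}\label{thm:families}
No two of the groups $G_{m,n}$ $(m\ne0,\ n>0)$ and $H_{m,n}$ $(m,n>0)$ have the same finite quotients. Each of them is determined by its finite quotients among all groups in $\mathcal{C}$.
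\end{thm}

An element $w$ of a finitely generated free group $F$ induces a measure on each finite group $Q$, namely the distribution of $\rho(w)$ for a uniformly random $\rho\in\hom(F,Q)$. The next statement was posed as a question or conjecture in \cite{AV11,Sh13,PP15}. It was known for primitive words \cite{PP15}, for commutators of two basis elements \cite{HMP20}, and for surface words and partial surface words \cite{Wi21,AF25,JSZ26}. It was also known to pass to powers \cite{HMP20}.

\begin{thm}\label{thm:words}
If $w,w'\in F$ induce the same measure on every finite group, then some automorphism of $F$ sends $w$ to $w'$.
\end{thm}

We do not compare $\Gamma$ with groups outside $\mathcal{C}$. In particular, we do not answer Remeslennikov's question on the absolute profinite rigidity of free groups.

The proof of Theorem \ref{thm:main} has two steps. A rigid vertex group $F$ in the JSJ decomposition of $\Gamma$ carries a pattern of lines, the axes of its edge groups. The finitely many lines through an edge of the Cayley tree satisfy a linear relation, which can be seen in the homology of finite covers. In Section 2 we show that every \emph{finite} relation among profinite lines is a sum of translates of these. A profinite isomorphism of patterns preserves finite relations, and this forces it to come from an isomorphism of the discrete groups. In Section 3 we use the same homology to recover the JSJ decomposition from the profinite completion.

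The geometry of line patterns that we use is due to Cashen and Macura \cite{CM11,Ca16}. The plan of matching two profinite Bass--Serre trees follows the work of Wilton and Zalesskii on 3-manifolds \cite{WZ19}. The idea that a rigid vertex behaves like a branching of surfaces comes from \cite{Wi12,AF25}.

\begin{nota}
\rm Let $\wh\Gamma$ denote the profinite completion of $\Gamma$. Two finitely generated groups have the same finite quotients if and only if their completions are isomorphic \cite[Section 3.2]{RZ10}. In a subgroup separable group, we identify the closure of a finitely generated subgroup with its completion.

The letter $N$ always denotes a normal subgroup of finite index. Stabilizers are indicated by subscripts, and actions on trees have no inversions. An object is \emph{periodic} if it is invariant under a subgroup of finite index.

For finite sets $A,B$, let $\#A$ be the number of elements and $A+B$ the symmetric difference. For an $\FF_2$-valued function $c$, put $c(A)=\sum_{x\in A}c(x)$.
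\end{nota}

\section{Line patterns}

Let $F$ be a free group of finite rank at least 2. A \emph{line pattern} is an $F$-set $\LL=\bigsqcup_{i=1}^sF/W_i$, where $s\ge1$ and the $W_i$ are pairwise non-conjugate maximal cyclic subgroups. For $\ell\in\LL$, let $w_\ell$ generate $F_\ell$. Given a basis of $F$, we identify $\ell$ with the axis of $w_\ell$ in the Cayley tree $X$. Only these axes will be called \emph{lines}. Put
$$\wh\LL=\bigsqcup\nolimits_i\wh F/\wh W_i=\varprojlim N\backslash\LL.$$
The following fact is well known.

\begin{lem}\label{lem:malnormal}
No nontrivial element of $\wh F$ fixes two points of $\wh\LL$.
\end{lem}
\begin{proof}
Let $x\ne y$. By M. Hall's theorem, we may choose $N$ so that every line projects to an embedded circle in $N\backslash X$, and so that $x,y$ determine different circles. Each of these two circles has an edge not in the other. Hence $\wh N_x,\wh N_y$ map injectively to $H_1(N;\wh\ZZ)$, with images intersecting trivially. So $\wh F_x\cap\wh F_y$ is a finite subgroup of $\wh F_x\cong\wh\ZZ$, and is trivial.
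\end{proof}

An \emph{isomorphism of completed patterns} is an isomorphism $\phi:\wh F\to\wh F'$ carrying the set of point stabilizers of $\wh\LL$ onto that of $\wh\LL'$. By Lemma \ref{lem:malnormal}, it induces an equivariant homeomorphism $\wh\LL\to\wh\LL'$, also denoted by $\phi$.

For an edge $e$ of $X$, let $\LL_e$ be the finite set of lines through $e$. A \emph{cycle} is a function $c:\LL\to\FF_2$ with $c(\LL_e)=0$ for all $e$. Periodic functions on $\LL$ are the same as continuous functions on $\wh\LL$. Looking at the coefficient of each edge of $N\backslash X$, we see that an $N$-invariant function $c$ is a cycle if and only if
\begin{align}
\sum_{x\in\wh N\backslash\wh\LL}c(x)[x]=0\quad\text{in}\quad H_1(\wh N;\FF_2)=H_1(N\backslash X;\FF_2), \label{eq:cycle}
\end{align}
where $[x]$ is the class of any topological generator of $\wh N_x$. Thus periodic cycles do not depend on the basis. They are preserved by $\wh F$ and by isomorphisms of completed patterns.

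We call $\LL$ a \emph{surface pattern} if $F$ is the fundamental group of a compact surface whose boundary components correspond to the $W_i$. In this case, (\ref{eq:cycle}) shows that the periodic cycles are the two constant functions. We call $\LL$ \emph{rigid} if the space obtained from $\partial X$ by identifying the two ends of each line is connected and has no cut point or cut pair. From Cashen's relative JSJ theorem \cite{Ca16} we need:
\begin{itemize}
\item[(C1)] If $\LL$ is rigid and $F$ acts on a tree with cyclic (possibly trivial) edge stabilizers, each $w_\ell$ fixing a vertex, then $F$ fixes a vertex.
\item[(C2)] If $F$ has no free splitting relative to the $W_i$, then it has a (possibly trivial) cyclic splitting relative to them with the following property. In each nonabelian vertex group, the pattern induced by the incident edge groups and the conjugates of the $W_i$ is rigid or a surface pattern.
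\end{itemize}

For the rest of this section, $\LL$ is rigid. Directly from the definition:
\begin{itemize}
\item[(R)] Let $\xi,\eta\in\partial X$ be distinct. A locally constant function on $\partial X-\{\xi,\eta\}$ is constant if it takes equal values at the two ends of every line ending at neither $\xi$ nor $\eta$.
\end{itemize}
The \emph{Whitehead graph} at a vertex $v$ of $X$ has as vertices the edges at $v$, two of them being joined when a line contains both. We use a basis minimizing the total cyclic length of the generators of the $W_i$. By Whitehead's lemma, this graph is then connected and has no cut vertex (see \cite{CM11}).

\subsection{Cuts}

A \emph{colouring} is a continuous function $u:\partial X\to\FF_2$. Its \emph{cut} $\delta u$ is the set of lines whose ends have different colours. A \emph{half-tree} is a component of the complement of an open edge. Every colouring is a sum of indicator functions of boundaries of half-trees, so the cuts are exactly the finite sums of the sets $\LL_e$. Linear algebra now gives two facts:
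\begin{itemize}
\item a finite set $A\subset\LL$ is a cut if and only if $c(A)=0$ for all cycles $c$;
\item if $\mathcal{S}\subset\LL$ contains no nonempty cut, then every function $\mathcal{S}\to\FF_2$ extends to a cycle.
\end{itemize}

\begin{lem}\label{lem:cuts}
{\rm(a)} If a colouring $u$ is not constant on the boundary of a half-tree, then this half-tree contains a line of $\delta u$.

{\rm(b)} The only cuts contained in $\LL_e$ are $\emptyset$ and $\LL_e$.

{\rm(c)} Every nonempty cut has at least three lines.
\end{lem}
\begin{proof}
(a) By compactness, the given half-tree contains a minimal half-tree on whose boundary $u$ is not constant. Let $e$ be the edge cutting it off, and $v$ the endpoint of $e$ in it. Then $u$ is constant beyond each of the other edges at $v$, and both colours occur. The Whitehead graph at $v$ remains connected after deleting $e$, which gives the required line.

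(b) If $\delta u\subset\LL_e$, then by (a), $u$ is constant on either side of $e$.

(c) If $\#\delta u\le2$, choose $\{\xi,\eta\}$ to contain an end of each line of $\delta u$. By (R) and continuity, $u$ is constant.
\end{proof}

The next lemma plays the role of Greendlinger's lemma in small cancellation theory. An \emph{$R$-ball} is a closed ball of radius $R$ about a vertex of $X$.

\begin{lem}\label{lem:small}
For each $r\ge1$ there is $R=R(r)$ with the following property. If $A$ is a nonempty cut and every $R$-ball meets at most $r$ lines of $A$, then there is a nonempty cut $B$, all of whose lines meet one $R$-ball, such that $\#(B-A)\le1$.
\end{lem}
\begin{proof}
Choose $b$ so that no two lines share a segment of length $b$. The \emph{branches} of a segment $\sigma=(v_{-L},\ldots,v_L)$ are the half-trees disjoint from $\sigma$ which are joined by an edge to some $v_i$ with $|i|<L$. There exists $L>b$ such that, for every $\sigma$,
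\begin{itemize}
\item[$(\ast)$] if each branch is given a colour in $\FF_2$ and no line joins branches of different colours, then all branches at $v_0,\ldots,v_b$ have the same colour.
\end{itemize}
Otherwise, take counterexamples with $L\to\infty$, translated so that $v_0=1$. A subsequence converges to a bi-infinite geodesic with coloured branches, violating (R). Put $R=(r+1)(2L+1)$.

Write $A=\delta u$. Root $X$ at $1$, and let $X_v$ be the subtree spanned by $v$ and its descendants. Call $v$ \emph{mixed} if $u$ is not constant on $\partial X_v$. The \emph{top} of a line is its vertex nearest to the root. There are finitely many mixed vertices, and the top of each line of $A$ is one of them. Let $v$ be a mixed vertex of maximal depth. If this depth is at most $R$, take $B=A$.

Otherwise, let $a$ be the ancestor of $v$ at distance $R$. Each line of $A$ in $X_a$ has its top in the $R$-ball about $a$, so there are at most $r$ such lines. For each of them, mark the vertex of $[a,v]$ nearest to its top. Then $[a,v]$ contains a descending segment $\sigma=(v_{-L},\ldots,v_L)$ without marked vertices. No line of $A$ lies in a branch of $\sigma$, so $u$ is constant on the boundary of each branch, by Lemma \ref{lem:cuts}(a). No line of $A$ joins two branches, since its top would lie on $\sigma$. By $(\ast)$, after adding a constant to $u$, the branches at $v_0,\ldots,v_b$ have colour $0$.

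Let $u'$ equal $u$ on $\partial X_{v_0}$ and $0$ elsewhere, and put $B=\delta u'$. The lines of $B$ contained in $X_{v_0}$ are those of $A$ contained in $X_{v_0}$. There is at least one, because $v_0$ is mixed. Any other line of $B$ leaves $X_{v_0}$ and has an end of colour $1$ in $\partial X_{v_0}$, so it contains $[v_0,v_{b+1}]$. There is at most one such line. All lines of $B$ meet the $R$-ball about $a$.
\end{proof}

Call $\mathcal{S}\subset\LL$ \emph{sparse} if no $R(2)$-ball meets two of its lines. The following is a variant of \cite[Theorem 8]{Wi12}.

\begin{lem}\label{lem:sparse}
If $\mathcal{S}$ is sparse, then every nonempty cut has at least two lines outside $\mathcal{S}$.
\end{lem}
\begin{proof}
Let $A$ be a smallest counterexample, and apply Lemma \ref{lem:small} with $r=2$. Since $\#B\ge3$, the cut $B$ consists of one line of $A\cap\mathcal{S}$, the unique line of $A-\mathcal{S}$, and one line outside $A$. Then $A+B$ is a counterexample with $\#A-1$ lines.
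\end{proof}

\subsection{Periodic cycles}

We produce periodic cycles by a counting argument of the kind used for Leighton's theorem \cite{Le82}; compare also the flatness results in \cite{GJ23}. It is stated for general trees, as it will be used again in Section 3.

\begin{lem}\label{lem:matching}
Let a group $U$ act on a tree $T$ with finite quotient, and suppose that $U$ induces the full profinite topology on each vertex stabilizer. Suppose given, $U$-equivariantly, nonempty affine spaces $\Omega_v,\Omega_e$ over $\FF_2$ for the vertices and edges, and surjective affine maps $\Omega_v\to\Omega_e$ whenever $v$ is an endpoint of $e$. Assume that each $\Omega_e$ is finite and that the $U_v$-orbits in each $\Omega_v$ are finite. Then any element of any $\Omega_v$ belongs to a periodic family $(\omega_v)\in\prod_v\Omega_v$ which is compatible along every edge.
\end{lem}
\begin{proof}
There are finitely many $U_v$-orbits of edges at $v$. So, passing to affine spans of finitely many orbits, we may assume that each $\Omega_v$ is finite. Choose $N\lhd U$ such that $N_v$ acts trivially on $\Omega_v$ for all $v$. Then $N_e$ acts trivially on $\Omega_e$, and the spaces and maps descend to the finite graph $Y=N\backslash T$.

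The numbers $\#\Omega_v$ are powers of 2; let $M$ be the largest. Over each vertex $v$ of $Y$ place $M$ points labelled by $\Omega_v$, using all labels equally often. The fibres of a surjective affine map have equal size. Hence, for an edge $e$ and $\omega\in\Omega_e$, exactly $M/\#\Omega_e$ points over either end of $e$ have a label mapping to $\omega$. Join these two sets by a perfect matching.

This builds a finite cover $\widetilde Y\to Y$. Lift $T\to Y$ to $\widetilde Y$ so that the given vertex receives the given label, and pull back the labels. The resulting family is compatible. It is periodic because $N$ permutes the finitely many lifts.
\end{proof}

\begin{lem}\label{lem:periodic}
Let $c$ be a cycle, $v$ a vertex of $X$, and $\mathcal{S}\subset\LL$ a periodic (possibly empty) set such that $c|_{\mathcal{S}}$ is periodic. Then some periodic cycle agrees with $c$ on $\mathcal{S}$ and on all lines through $v$.
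\end{lem}
\begin{proof}
Let $\Omega$ be the affine space of cycles agreeing with $c$ on $\mathcal{S}$. It is invariant under a subgroup $U$ of finite index. For each vertex or edge $x$, let $\Omega_x$ consist of the restrictions of elements of $\Omega$ to the lines through $x$. Since lines are connected, a compatible family defines a function on $\LL$, and this function belongs to $\Omega$. Now apply Lemma \ref{lem:matching}.
\end{proof}

\subsection{Profinite cuts}

A \emph{profinite cut} is a finite set $A\subset\wh\LL$ with $c(A)=0$ for all periodic cycles $c$. Every sum of $\wh F$-translates of cuts is a profinite cut. The main point of this section is the converse.

\begin{lem}\label{lem:key}
Every profinite cut is a finite sum of $\wh F$-translates of cuts.
\end{lem}
\begin{proof}
Let $A$ be a profinite cut with $r=\#A>0$. By induction, it suffices to find a cut $B$ and $\gamma\in\wh F$ with $\#(A+\gamma B)<r$.

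Put $R=R(r)$, and let $\mathcal{B}$ be the finite set of lines meeting the $R$-ball about $1$. Choose $N$ so that:
\begin{itemize}
\item[(i)] each of $A$ and $\mathcal{B}$ injects into $N\backslash\LL$;
\item[(ii)] if a subset of $\mathcal{B}$ has an $\wh F$-translate in $\wh NA$, then it has one in $A$.
\end{itemize}
Condition (ii) holds for all sufficiently small $N$. Indeed, for each $B_0\subset\mathcal{B}$, the compact sets $\{\gamma\colon\gamma B_0\subset\wh NA\}$ decrease with $N$ and have intersection $\{\gamma\colon\gamma B_0\subset A\}$.

Put $\mathcal{S}=\LL\cap\wh NA$, a union of $r$ orbits of $N$. Suppose $\mathcal{S}$ contains no nonempty cut. Then the function on $\mathcal{S}$ which is $1$ on one orbit and $0$ on the others extends to a cycle, and by Lemma \ref{lem:periodic} to a periodic cycle $c$. By continuity $c(A)=1$, a contradiction.

So $\mathcal{S}$ contains a nonempty cut. By (i) and the normality of $N$, every $R$-ball meets at most $r$ lines of $\mathcal{S}$. Lemma \ref{lem:small} yields a nonempty cut $B$, contained in a translate of $\mathcal{B}$, with at most one line outside $\mathcal{S}$. By (ii), some translate $\gamma B$ has at most one point outside $A$. As $\#B\ge3$, we get $\#(A+\gamma B)<r$.
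\end{proof}

\begin{lem}\label{lem:connected}
If $\LL$ is partitioned so that each part meets each $\LL_e$ in a profinite cut, then there is only one part.
\end{lem}
\begin{proof}
By Lemma \ref{lem:periodic}, every cycle agrees on $\LL_e$ with a periodic one. So a profinite cut contained in $\LL_e$ is a cut. By Lemma \ref{lem:cuts}(b), each $\LL_e$ lies in a single part. Since the Whitehead graphs are connected, adjacent edges give the same part.
\end{proof}

Let $\mathcal{T}$ be the abstract bipartite graph with vertex set $(\wh F/F)\sqcup\wh\LL$ and edge set $\bigsqcup_i\wh F/W_i$, where $\gamma W_i$ joins $\gamma F$ to $\gamma\wh W_i$. The neighbours of the vertex $\gamma F$ are the points of $\gamma\LL$, and its stabilizer is $\gamma F\gamma^{-1}$. The edge stabilizers are infinite cyclic.

\begin{lem}\label{lem:forest}
$\mathcal{T}$ is a forest.
\end{lem}
\begin{proof}
A circuit, translated so as to start at the vertex $F$, gives an equation
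$$w_{\ell_1}^{\alpha_1}\cdots w_{\ell_k}^{\alpha_k}=f\in F,\qquad k\ge1,\quad \ell_j\in\LL,\quad \ell_j\ne\ell_{j+1},\quad \alpha_j\in\wh\ZZ-\ZZ.$$
Consecutive $w_{\ell_j}$ do not commute, so the cancellation between their powers is bounded. Hence there is $M$ such that $w_{\ell_1}^{a_1}\cdots w_{\ell_k}^{a_k}\ne f$ for all integers $a_j$ with $\min_j|a_j|>M$. Choose $q\ge1$ such that no $\alpha_j$ is congruent modulo $q$ to an integer in $[-M,M]$. Then $f$ lies in the closure of
$$\big\{w_{\ell_1}^{a_1}\cdots w_{\ell_k}^{a_k}\colon a_j\in\ZZ,\ a_j\equiv\alpha_j \bmod q\big\},$$
but not in this set. However, the set is a translate of a product of cyclic subgroups. By Ribes and Zalesskii \cite{RZ93}, a product of finitely many finitely generated subgroups of $F$ is closed in the profinite topology. This is a contradiction.
\end{proof}

\subsection{The result}

\begin{thm}\label{thm:rigid}
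Let $\LL,\LL'$ be rigid patterns in $F,F'$, and let $\phi:\wh F\to\wh F'$ be an isomorphism of completed patterns. After composing $\phi$ with an inner automorphism of $\wh F'$, we have $\phi(F)=F'$ and $\phi(\LL)=\LL'$.
\end{thm}
\begin{proof}
Let $\mathcal{T}'$ be the forest associated to $\LL'$. Each $\phi(\LL_e)$ is a profinite cut, and each translate of a cut of $\LL'$ lies in one component of $\mathcal{T}'$. So by Lemma \ref{lem:key}, every component of $\mathcal{T}'$ meets $\phi(\LL_e)$ in a profinite cut. By Lemma \ref{lem:connected}, $\phi(\LL)$ lies in a single component.

Through $\phi$, the group $F$ acts on this tree with cyclic edge stabilizers, and $w_\ell$ fixes $\phi(\ell)$. By (C1), it fixes a vertex. Since $F$ is nonabelian, the vertex has the form $\gamma F'$, and after conjugating we may assume $\gamma=1$. Now $\phi(F)$ is a finitely generated dense subgroup of $F'$, so it equals $F'$ by M. Hall's theorem.

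For $\ell\in\LL$, the element $\phi(w_\ell)$ fixes the path from the vertex $F'$ to $\phi(\ell)$. The second vertex of this path lies in $\LL'$, and it equals $\phi(\ell)$ by Lemma \ref{lem:malnormal}. Thus $\phi(\LL)$ is an $F'$-invariant subset of $\LL'$. It meets every orbit, so $\phi(\LL)=\LL'$.
\end{proof}

\section{Graphs of free groups}

A splitting of a group is \emph{normal} if it is either a single vertex carrying a closed hyperbolic surface group, or a finite bipartite graph of groups as follows. The vertices are divided into \emph{cyclic} ones, with group $\ZZ$, and \emph{large} ones, with nonabelian free group. In the Bass--Serre tree,
\begin{itemize}
\item[(N1)] the edges at each large vertex form a rigid pattern or a surface pattern for its stabilizer;
\item[(N2)] each cyclic vertex has finite valence at least 2, and has a rigid neighbour if its valence is 2.
\end{itemize}
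Accordingly we speak of \emph{rigid} and \emph{surface} vertices. A closed surface also counts as a large vertex of surface type.

Every one-ended hyperbolic group in $\mathcal{C}$ has a normal splitting, namely its JSJ decomposition \cite{Bo98}. We recall the construction. Start from a nontrivial minimal splitting with free vertex groups and infinite cyclic edge groups, in which no nonabelian vertex group splits freely relative to its incident edge groups. (The last condition is automatic for a one-ended group.) Refine the nonabelian vertex groups by (C2), and pass to the tree of cylinders for commensurability \cite{GL11}. Cylinder stabilizers are cyclic by hyperbolicity. Finally, at each cyclic vertex of valence 2 with no rigid neighbour, glue the surfaces along an annulus or attach a M\"obius band. A vertex group which was rigid at the start survives with the same pattern.

Let $\Gamma\in\mathcal{C}$ be hyperbolic. Finitely generated subgroups of $\Gamma$ belong to $\mathcal{C}$. So by Grushko's theorem we may write
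$$\Gamma=\Gamma_1\ast\cdots\ast\Gamma_p\ast F_q,$$
where $F_q$ is free of rank $q$ and each $\Gamma_i$ has a normal splitting. Fix any such data. Add a vertex with trivial group, carrying $q$ loops and joined by an edge to one large vertex of each $\Gamma_i$. This gives a splitting of $\Gamma$; let $T$ be its Bass--Serre tree. Edges with nontrivial stabilizer are called \emph{essential}.

The group $\Gamma$ is subgroup separable \cite{Wise00}. Hence $\wh T=\varprojlim N\backslash T$ is a profinite tree containing $T$, with $\wh\Gamma\backslash\wh T=\Gamma\backslash T$. The stabilizer in $\wh\Gamma$ of a vertex or edge of $T$ is the completion of its stabilizer in $\Gamma$. For this and the following facts, see \cite[Chapters 2, 4, 6]{Ri17}.
\begin{itemize}
\item[(P1)] Connected closed subgraphs of a profinite tree are profinite subtrees. So is the fixed set of a closed subgroup, if nonempty.
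\item[(P2)] A profinite tree on which a profinite group acts contains a minimal invariant profinite subtree. If such a subtree is not a single vertex, then it is the only minimal one.
\item[(P3)] As an abstract graph, $\wh T$ is a forest.
\end{itemize}
We call the components of the abstract graph $\wh T$ its \emph{path components}.

\begin{lem}\label{lem:fixed}
If $1\ne g\in\wh\Gamma$ fixes more than one vertex of $\wh T$, then its fixed vertices are one cyclic vertex and some of its neighbours.
\end{lem}
\begin{proof}
Let $S$ be the fixed set. It is connected by (P1), so a continuous $\FF_2$-valued function on its vertices is constant if it agrees at the two ends of each edge. The edges of $S$ form a compact set, so their endpoints form a closed set. Every vertex of $S$ is an endpoint, as otherwise the indicator of a small clopen neighbourhood would contradict connectedness.

By Lemma \ref{lem:malnormal}, an edge of $S$ is determined by its large endpoint, and it depends continuously on this endpoint by compactness. Collapsing the edges therefore retracts the vertex set of $S$ continuously onto its set of cyclic vertices. By connectedness, there is only one cyclic vertex.
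\end{proof}

\subsection{Cycles on the Bass--Serre tree}

For each vertex $v$ of $T$, define a vector space $Z_v$:
\begin{itemize}
\item if $v$ is rigid, $Z_v$ is the space of periodic cycles of its pattern;
\item if $v$ is a surface vertex, $Z_v=\FF_2$, viewed as constant functions;
\item if $v$ is cyclic, $Z_v$ is the space of $\FF_2$-valued functions with sum zero on the edges at $v$;
\item if $\Gamma_v=1$, then $Z_v=0$.
\end{itemize}
An element of $Z_v$ has a value on each essential edge at $v$; give it the value $0$ on the other edges. Let $Z$ be the space of periodic families $c=(c_v)\in\prod_vZ_v$ which agree along all edges. Such a family is a periodic function on the essential edges and the closed surface vertices. It extends continuously to $\wh T$, so $c_v$ makes sense for every vertex of $\wh T$.

Realize $\Gamma$ by a graph of spaces, an aspherical 2-complex made of graphs, annuli and closed surfaces. The $N$-invariant elements of $Z$ are exactly the mod 2 cellular 2-cycles of the cover corresponding to $N$, and pulling back cycles is the transfer. Moreover, $\Gamma$ and its subgroups of finite index are good in the sense of Serre \cite[Theorem 1.5]{JSZ26}. Taking limits along transfers, we get
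\begin{align}
Z=\varinjlim H_2(N;\FF_2)=\varinjlim H_2(\wh N;\FF_2). \label{eq:intrinsic}
\end{align}
So the $\wh\Gamma$-module $Z$ depends only on $\wh\Gamma$.

\begin{lem}\label{lem:extend}
{\rm(a)} For each vertex $v$ of $T$, the map $Z\to Z_v$ is surjective.

{\rm(b)} Let $S_1,\ldots,S_k$ be finite subtrees in distinct path components of $\wh T$, and let $c\in Z$. Then some $c'\in Z$ agrees with $c$ at all vertices of $S_1$ and vanishes at all vertices of $S_2,\ldots,S_k$.
\end{lem}
\begin{proof}
(a) Evaluation on an essential edge maps $Z_v$ onto $\FF_2$. For rigid $v$, this follows from Lemmas \ref{lem:cuts}(c) and \ref{lem:periodic}. Apply Lemma \ref{lem:matching} with $\Omega_v=Z_v$, taking $\Omega_e=\FF_2$ for essential $e$ and $\Omega_e=0$ otherwise.

(b) Choose $N$ so that:
\begin{itemize}
\item $c$ is $N$-invariant;
\item for cyclic $v$, the group $N_v$ fixes every edge at $v$;
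\item for rigid $v$, every $N_v$-orbit of lines is sparse;
\item the images of the $S_j$ in $N\backslash T$ are at pairwise distance greater than 8.
\end{itemize}
The last condition can be met because paths of bounded length in all $N\backslash T$ would give a path in $\wh T$, by compactness. Let $Y$ be a connected finite cover of the graph $N\backslash T$ with girth greater than $8+\max_j\#S_j$. Then $Y=U\backslash T=\wh U\backslash\wh T$ for a subgroup $U\le N$ of finite index, and $U_v=N_v$ for all $v$.

Call a vertex \emph{thin} if it is a surface vertex or a cyclic vertex of valence 2. Let $M_j$ be the set of vertices of $Y$ that can be reached from the image of $S_j$ by a path of essential edges whose vertices, after the first, are thin. Paths of length zero are allowed. By (N2), $M_j$ lies within distance 3 of that image. Put $M=\bigcup_jM_j$. The distance and girth conditions imply that different $M_j$ are disjoint and non-adjacent, and that each vertex outside $M$ has at most one edge to $M$. If that edge is essential, the vertex is not thin.

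For $v\in T$ over $M_1$ put $\Omega_v=\{c_v\}$, and for $v$ over another $M_j$ put $\Omega_v=\{0\}$. This prescribes a value on each edge $e$ at these vertices; let $\Omega_e$ consist of that value. Define the other $\Omega_e$ as in (a). For each remaining vertex $v$, let $\Omega_v$ consist of the elements of $Z_v$ with the prescribed values.

Suppose such a vertex $v$ has a prescribed essential edge. If $v$ is cyclic, exactly one of its edges is prescribed, out of at least three. If $v$ is rigid, a constant value is prescribed on one sparse orbit, and Lemmas \ref{lem:sparse} and \ref{lem:periodic} allow either value on any one further line. In all cases $\Omega_v$ is nonempty and maps onto each $\Omega_e$. Lemma \ref{lem:matching} gives $c'\in Z$, which has the required values on the $S_j$ by continuity.
\end{proof}

\subsection{Invariant functionals}

Put $D=\hom(Z,\FF_2)$. For a path component $\KK$ of $\wh T$, let $D_\KK$ consist of those $d\in D$ for which there is a finite set of vertices of $\KK$ such that $d(c)=0$ whenever $c$ vanishes at all of them. Then
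\begin{align}
\text{the sum of the subspaces $D_\KK\subset D$ is direct.} \label{eq:direct}
\end{align}
Indeed, suppose $d_1+\cdots+d_k=0$, the terms belonging to distinct path components. For $c\in Z$, Lemma \ref{lem:extend}(b) gives $c'$ with $d_1(c)=d_1(c')=\sum_jd_j(c')=0$.

\begin{lem}\label{lem:local}
Suppose a closed subgroup $C\cong\wh\ZZ$ of $\wh\Gamma$ fixes $0\ne d\in D$. Then $d\in D_\KK$ for a unique path component $\KK$, and $C$ fixes a vertex of $\KK$.
\end{lem}
\begin{proof}
Uniqueness follows from (\ref{eq:direct}). Let $P$ be the Sylow 2-subgroup of $C$. It is isomorphic to the 2-adic integers, so its nontrivial closed subgroups are open. For $c\in Z$, let $\Sigma_c$ be the closed subgraph of $\wh T$ formed by the vertices and edges where $c$ is nonzero. We claim:
\begin{itemize}
\item[$(\ast\ast)$] if $d(c)\ne0$, then $\Sigma_c$ contains a profinite subtree invariant under an open subgroup of $P$.
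\end{itemize}
Let $P_0$ be an open subgroup of $P$ fixing $c$, with topological generator $g$. The connected components of $\Sigma_c$, in the profinite sense, form a profinite space $\Xi=\varprojlim\pi_0(\wh N\backslash\Sigma_c)$, and they are subtrees by (P1). If the conclusion of $(\ast\ast)$ fails, then $P_0$ acts freely on $\Xi$. A free action of a profinite group on a profinite space has a continuous section \cite[Lemma 5.6.5]{RZ10}, so $\Xi\cong P_0\times(P_0\backslash\Xi)$ equivariantly. Projecting to $P_0/2P_0$ gives a continuous $f:\Xi\to\FF_2$ with $f+gf=1$. The product $fc$ is continuous, and equals $c_v$ or $0$ at each vertex $v$. So $fc\in Z$, and
$$d(c)=d(fc)+d(g(fc))=0.$$
This proves $(\ast\ast)$.

Assume that $P$ acts freely on $\wh T$. By (P2), it has a unique minimal subtree $\Lambda$. Each open subgroup of $P$ also has a unique minimal subtree, which is $P$-invariant and hence contains $\Lambda$. Fix a vertex $v$ of $\Lambda$. By $(\ast\ast)$, $d(c)\ne0$ implies $c_v\ne0$. So $d\in D_\KK$ for the path component $\KK$ of $v$, and by uniqueness $P$ preserves the ordinary tree $\KK$. Each element of $P$ is a $3^j$-th power for all $j$, so it has translation length zero on $\KK$. This contradicts freeness.

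Thus the set $\Phi$ of vertices with nontrivial stabilizer in $P$ is nonempty. It is the increasing union of the sets of vertices fixed by the $2^jP$. By Lemma \ref{lem:fixed}, it is a single vertex, or a cyclic vertex with some of its finitely many neighbours. As $C$ preserves $\Phi$, it fixes a vertex of $\Phi$.

Finally, let $d(c)\ne0$. We may shrink the open subgroup in $(\ast\ast)$ so that it fixes a vertex of $\wh T$. By (P2), all its minimal subtrees are then single vertices. Hence $\Sigma_c$ meets $\Phi$. So $d\in D_\KK$, where $\KK$ contains $\Phi$.
\end{proof}

Let $\Gamma'\in\mathcal{C}$ be another hyperbolic group, with the corresponding data marked by primes. Let $\wh T_0\subset\wh T$ consist of the large vertices, the cyclic vertices and the essential edges.

\begin{lem}\label{lem:trees}
An isomorphism $\phi:\wh\Gamma\to\wh\Gamma'$ induces a $\phi$-equivariant isomorphism of graphs $\psi:\wh T_0\to\wh T'_0$, which preserves cyclic, rigid and surface vertices.
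\end{lem}
\begin{proof}
Identify $\wh\Gamma$ with $\wh\Gamma'$ by $\phi$, and $D$ with $D'$ by (\ref{eq:intrinsic}). Let $v$ be a large vertex of $T$. We show that $\Gamma_v$, and hence $\wh\Gamma_v$, fixes a vertex of $\wh T'$.

Suppose $v$ is a surface vertex. The functional $c\mapsto c_v$ is fixed by $\wh\Gamma_v$, and is nonzero by Lemma \ref{lem:extend}(a). Apply Lemma \ref{lem:local} to $\wh T'$ and to the closure of each nontrivial cyclic subgroup of $\Gamma_v$. We obtain a $\Gamma_v$-invariant path component in which every element of $\Gamma_v$ fixes a vertex. Being finitely generated, $\Gamma_v$ fixes a vertex, by Serre's lemma.

Suppose $v$ is rigid, with pattern $\LL$. For $\ell\in\LL$, the nonzero functional $d_\ell:c\mapsto c(\ell)$ is fixed by the closure of $\langle w_\ell\rangle$. Lemma \ref{lem:local} assigns to it a path component $\KK_\ell$ of $\wh T'$, in which $w_\ell$ fixes a vertex. Partition $\LL$ according to $\KK_\ell$. For each edge $e$ of the Cayley tree of $\Gamma_v$, we have $\sum_{\ell\in\LL_e}d_\ell=0$. By (\ref{eq:direct}), the terms from each part sum to zero. By Lemma \ref{lem:extend}(a), each part therefore meets $\LL_e$ in a profinite cut. By Lemma \ref{lem:connected}, all $\KK_\ell$ coincide. The free group $\Gamma_v$ acts on this tree with abelian, hence cyclic, edge stabilizers. It fixes a vertex by (C1).

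By Lemma \ref{lem:fixed} and (P3), a nonabelian subgroup fixes at most one vertex of either tree, and any vertex it fixes is large. Applying the above also to $\phi^{-1}$, we get an equivariant bijection between large vertices which preserves stabilizers. By Lemma \ref{lem:fixed} again, cyclic vertices correspond, through their sets of neighbours, to the maximal sets of at least two large vertices with nontrivial common stabilizer. So the bijection extends to an isomorphism $\psi$ of graphs.

Closed surface vertices are the isolated vertices of $\wh T_0$. At any other large vertex, $\phi$ gives an isomorphism of completed patterns. A surface pattern has just one nonzero periodic cycle, while a rigid pattern has more, by Lemmas \ref{lem:cuts}(c) and \ref{lem:periodic}. Hence $\psi$ preserves types.
\end{proof}

\subsection{The result}

Choose generators $t_o$ of the stabilizers of the cyclic vertices $o$ of $T$, with $t_{\gamma o}=\gamma t_o\gamma^{-1}$, and extend this choice $\wh\Gamma$-equivariantly to $\wh T$. For an edge $e$ at $o$, put $k_e=[\wh\Gamma_o:\wh\Gamma_e]$ and $w_e=t_o^{k_e}$. We use the same symbols in the finite graph $Y_0=\wh\Gamma\backslash\wh T_0$, where $w_e$ is defined up to conjugacy in the adjacent large vertex group. The graph $Y_0$ is the disjoint union of the graphs of $\Gamma_1,\ldots,\Gamma_p$.

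\begin{thm}\label{thm:assemble}
An isomorphism $\phi:\wh\Gamma\to\wh\Gamma'$ identifies $Y_0$ with $Y'_0$, preserving the types of vertices and the numbers $k_e$. There are signs $\epsilon_o$ for the cyclic vertices, and isomorphisms $f_v:\Gamma_v\to\Gamma'_v$ for the large vertices, such that $f_v(w_e)$ is conjugate in $\Gamma'_v$ to $(w'_e)^{\epsilon_o}$ whenever $e$ joins $v$ to $o$.

Consequently, there is an isomorphism $f:\Gamma\to\Gamma'$. If $\phi$ carries a given rigid vertex group of $\Gamma$, with its pattern, onto one of $\Gamma'$, then $f$ can be chosen to agree with $\phi$ on that group.
\end{thm}
\begin{proof}
The first assertion follows from Lemma \ref{lem:trees}. For a cyclic vertex $o$, write $\phi(t_o)=(t'_{\psi(o)})^{\mu_o}$. The unit $\mu_o\in\wh\ZZ^\times$ depends only on the orbit of $o$. Define $\epsilon_o\in\{\pm1\}$ by
$$\epsilon_o\equiv\mu_o\pmod 3.$$
For a large vertex $v$, composing $\phi$ with a conjugation gives an isomorphism $\phi_v:\wh\Gamma_v\to\wh\Gamma'_v$. It sends each $w_e$ to a $\wh\Gamma'_v$-conjugate of $(w'_e)^{\mu_o}$.

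If $v$ is rigid, then by Theorem \ref{thm:rigid} we may assume that $\phi_v$ restricts to an isomorphism $f_v$ of the discrete groups and patterns. It sends generators of edge groups to generators. So $\mu_o=\pm1$, and hence $\mu_o=\epsilon_o$, for each $o$ adjacent to $v$.

Suppose $v$ is a surface with boundary. The map induced by $\phi_v$ on $H_1(-;\FF_3)$ sends $[w_e]$ to $\epsilon_o[w'_e]$. The boundary classes of a compact connected surface are dependent over $\FF_3$ exactly when it is orientable. In that case their only relation, up to sign, is the one given by the boundary orientation. So the two surfaces have the same orientability, as well as the same rank and number of boundary components. In the orientable case, the correspondence $w_e\mapsto(w'_e)^{\epsilon_o}$ respects boundary orientations, for suitable orientations of the surfaces. In the non-orientable case, each boundary component can be reversed independently by a homeomorphism. By the classification of surfaces, a homeomorphism induces the required $f_v$.

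If $v$ is a closed surface, then $\Gamma_v$ and $\Gamma'_v$ have the same abelianization, and so are isomorphic.

Together with $t_o\mapsto(t'_o)^{\epsilon_o}$, the maps $f_v$ form an isomorphism of graphs of groups on each component of $Y_0$. Hence $p=p'$ and, after reordering, $\Gamma_i\cong\Gamma'_i$. This isomorphism may be taken to extend $f_v$ at a chosen base vertex. Comparing $H_1(-;\FF_2)$ gives $q=q'$. For the last assertion, use the given rigid vertex as a base vertex, with $f_v=\phi|_{\Gamma_v}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:assemble}, it remains to show that $\Gamma'$ is hyperbolic (compare \cite{Mo24}). The torsion-free hyperbolic group $\Gamma$ is virtually compact special \cite{HW10,Ag13}. Hence every finitely generated pro-$p$ subgroup of $\wh\Gamma\cong\wh\Gamma'$ is free pro-$p$, for each prime $p$ \cite[Theorem F]{WZ17}.

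Assume that $ta^it^{-1}=a^j$ in $\Gamma'$, with $a\ne1$ and $0<|i|<|j|$. Then $a$ has translation length zero in a defining splitting of $\Gamma'$, so we may assume that it lies in a vertex group. Take a large prime $p\nmid ij$. Using the truncated Magnus embedding modulo $p$, map each vertex group onto a finite group of exponent $p$, so that $a$ and all nontrivial edge generators survive. These quotients form a graph of finite groups, whose fundamental group is residually finite. So $a$ has order $p$ in some finite quotient of $\Gamma'$.

The Sylow $p$-subgroup of the closure of $\langle a\rangle$ in $\wh\Gamma'$ is therefore nontrivial, and hence is a copy of the $p$-adic integers. The element $t$ acts on it by the unit $j/i$, which has infinite order. Together with the Sylow $p$-subgroup of the closure of $\langle t\rangle$, it generates a nonabelian metabelian pro-$p$ group. This is a contradiction.

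Since no such relation holds, $\Gamma'$ is subgroup separable \cite[Theorem 5.1]{Wise00}. If it were not hyperbolic, it would contain some ${\rm BS}(i,\pm i)$, hence $\ZZ^2$. Then $\wh\Gamma'$ would contain $\wh\ZZ^2$, which is again impossible.
\end{proof}

\begin{rmk}\label{rmk:sharp}
\rm The theorem fails for arbitrary pairs in $\mathcal{C}$. Consider
$$\langle a,t\mid ta^4t^{-1}=a^9\rangle,\qquad \langle a,b,t\mid a^2=b^3,\ tb^2t^{-1}=a^3\rangle.$$
In finite quotients, $a$ and $b$ have orders prime to 6, so $b$ can be eliminated, and the two groups have the same finite quotients. In both groups, the elliptic elements are those $g$ for which $g^i,g^j$ are conjugate for some $0<|i|<|j|$. The maximal cyclic subgroups consisting of such elements are the vertex stabilizers. They form one conjugacy class in the first group and two in the second.
\end{rmk}

\section{The $G$ and $H$ families}

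For integers $r,k>0$ and $a,b\ne0$, let
$$\Gamma(r,a,b,k)=\langle z,w,y\mid y^{-1}z^ky=h\rangle,\qquad h=z^aw^{-r}z^bw^{r+1}.$$
The element $h$ is not a proper power in $\langle z,w\rangle$, and none of its nontrivial powers is conjugate there to a power of $z$. So this is a hyperbolic member of $\mathcal{C}$ \cite{BF92}. We change generators as in \cite{Ch20}, taking $(z,z^mx,y)$ for $G_{m,n}$ and $(z^{-1},x,yz)$ for $H_{m,n}$. This gives
\begin{align}
G_{m,n}\cong\Gamma(1,n,-m,n),\qquad H_{m,n}\cong\Gamma(m,n+1,-n,1). \label{eq:families}
\end{align}

Put $g=\gcd(a,b)$, $s=z^g$ and $F=\langle s,w\rangle$. Then $\Gamma(r,a,b,k)$ splits with vertex groups $\langle z\rangle$ and $F$, and two edges. These identify $z^g$ with $s$, and $z^k$ with $h$.

We use two classical facts, due to Nielsen. First, a cyclically reduced primitive word in a free group of rank two never contains both a letter and its inverse. So $h$ is not primitive in $F$. Second, if $(s,q)$ is a basis of $F$, then $q=s^iw^{\pm1}s^{i'}$ for some $i,i'$. Substituting, we find:
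\begin{itemize}
\item[$(\dagger)$] in any basis $(s,q)$, the reduced cyclic word $h$ has $2r+1$ letters $q^{\pm1}$. Their sign changes at two places, where the exponents of $s$ are $a/g$ and $b/g$.
\end{itemize}

\begin{lem}\label{lem:example}
The pattern in $F$ given by $\langle s\rangle,\langle h\rangle$ is rigid. Hence the above splitting is normal.
\end{lem}
\begin{proof}
The classes of $s,h$ form a basis of $H_1(F;\ZZ)$, so the pattern is not a surface pattern. By (C2), it suffices to exclude nontrivial one-edge splittings over a trivial or infinite cyclic group, with $s,h$ elliptic. Such a splitting cannot be an HNN extension, since $s,h$ generate the homology. In an amalgam, the edge group is a free factor of one side, by Shenitzer's theorem \cite{Sh55}. Counting ranks, we find a basis $(p,q)$ of $F$ for which the vertex groups are $\langle p\rangle$ and $\langle p^j,q\rangle$, with $j=0$ or $j\ge2$.

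The second group does not surject onto $H_1(F;\ZZ)$. So one of $s,h$ is conjugate into $\langle p\rangle$, and hence to $p^{\pm1}$. As $h$ is not primitive, we may assume that $p=s$ and that $h$ is conjugate into $\langle s^j,q\rangle$. By $(\dagger)$, $j$ divides the coprime integers $a/g,b/g$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
Suppose $\Gamma(r,a,b,k)$ and $\Gamma(r',a',b',k')$ have the same finite quotients, and apply Theorem \ref{thm:assemble} to the splittings in Lemma \ref{lem:example}. There is only one cyclic vertex. The two edges cannot be exchanged, because $s$ is primitive and $h'$ is not. Hence $g=g'$ and $k=k'$, and some isomorphism $F\to F'$ sends $s,h$ to conjugates of $(s')^\epsilon,(h')^\epsilon$, with a common sign $\epsilon$. By $(\dagger)$, $r=r'$ and $\{a,b\}=\{a',b'\}$ as unordered pairs.

Now look at (\ref{eq:families}). We have $k\in\{a,b\}$ exactly for the $G$ family, in which case $n=k$ and $m=k-a-b$. For the $H$ family, $m=r$ and $n=-\min\{a,b\}$. This proves the first assertion. The second is a case of Theorem \ref{thm:main}.
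\end{proof}

\section{Words in free groups}

Let $E$ be free on $a,b$. Choose a cyclically reduced word $u\in E$ which contains every reduced word of length 3 and has exponent sum 1 in $a$. Then $u$ is not a proper power, and there is a retraction $\rho:E\to\langle u\rangle$. By Cashen and Manning \cite{CM15}, the condition on subwords implies that the pattern given by $\langle u\rangle$ is rigid.

\begin{proof}[Proof of Theorem \ref{thm:words}]
By \cite[Theorem 2.2]{HMP20}, the hypothesis means that $\alpha(w)=w'$ for some $\alpha\in{\rm Aut}(\wh F)$. We may assume $w,w'\ne1$. Put
$$\Gamma=F\ast_{w^2=u}E,\qquad \Gamma'=F\ast_{(w')^2=u}E.$$
Both are hyperbolic, as $\langle u\rangle$ is malnormal in $E$ \cite{BF92}. By the universal property of amalgams, $\alpha$ and the identity of $\wh E$ define an isomorphism $\phi:\wh\Gamma\to\wh\Gamma'$.

Let $A$ be the smallest free factor of $F$ containing $w$. Then $\Gamma$ is the free product of $A\ast_{w^2=u}E$ and a free group. This amalgam is nontrivial, since $w^2$ does not generate $A$, and neither side splits freely relative to the edge group. So the construction at the start of Section 3 turns it into a normal splitting in which $E$, with the pattern of $\langle u\rangle$, is a rigid vertex group. The same holds for $\Gamma'$.

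By Theorem \ref{thm:assemble}, some isomorphism $\Gamma\to\Gamma'$ is the identity on $E$. The quotient of either group by the normal closure of $\ker\rho$ is $F$. We obtain an automorphism of $F$ sending $w^2$ to $(w')^2$, and therefore $w$ to $w'$.
\end{proof}

\end{document}
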